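\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Mb}{\mathbb{M}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\abs}[1]{\left|#1\right|}
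\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Rigidity of divisible domains in Grassmannians]{A short proof of the rigidity of divisible domains in real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Limbeek and Zimmer showed that for $p>1$ every convex divisible domain in the Grassmannian of $p$-planes in $\Rb^{2p}$ is a model of the symmetric space of $\PO(p,p)$. We give a short proof which uses only linear algebra and Alexandrov's theorem on the second derivatives of convex functions. The proof applies to $p$-planes in $\Rb^{p+q}$ for all $p,q>1$, as those authors conjectured their theorem should, and the group need not be discrete. An appendix removes the convexity assumption.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Gr_p(\Rb^{p+q})$ be the Grassmannian of $p$-planes in $\Rb^{p+q}$. The \emph{automorphism group} of an open subset $\Omega$ is its stabilizer
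\begin{align*}
\Aut(\Omega)=\{g\in\PGL_{p+q}(\Rb): g\Omega=\Omega\}.
\end{align*}
A subgroup of $\Aut(\Omega)$ acts \emph{cocompactly} if the translates of some compact subset of $\Omega$ cover $\Omega$. When $\Omega$ is bounded and convex in an affine chart and some discrete subgroup acts cocompactly, $\Omega$ is a \emph{convex divisible domain}.

The standard example is the open unit ball $\Bc_{q,p}$ of the operator norm in the chart of $q$-by-$p$ matrices. It is a model of the symmetric space of $\PO(p,q)$. In projective space, that is for $p=1$ or $q=1$, there are many other examples, including non-symmetric ones; see~\cite{B2008}. Van Limbeek and Zimmer discovered that this flexibility disappears in the middle Grassmannians.

\begin{theorem}[{\cite[Theorem 1.2]{vLZ}}]\label{thm:vlz}
For $p>1$, every convex divisible domain in $\Gr_p(\Rb^{2p})$ is projectively isomorphic to $\Bc_{p,p}$.
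\end{theorem}

The purpose of this paper is to give an elementary proof of Theorem~\ref{thm:vlz}. Neither the equality $p=q$ nor the discreteness of the group plays a role in it, so we obtain the following.

\begin{theorem}\label{thm:main}
Suppose $p,q>1$ and $\Omega\subset\Gr_p(\Rb^{p+q})$ is a non-empty open set which is bounded and convex in an affine chart. If $\Aut(\Omega)$ acts cocompactly on $\Omega$, then $g\Omega=\Bc_{q,p}$ for some $g\in\PGL_{p+q}(\Rb)$.
\end{theorem}

This contains Theorem~\ref{thm:vlz} and the real case of~\cite[Conjecture 1.7]{vLZ}. Convexity is used only to find one boundary point at which $\partial\Omega$ is twice differentiable. In Appendix~\ref{sec:nonconvex}, which is not needed for Theorem~\ref{thm:main}, we find such a point without convexity.

\begin{theorem}\label{thm:nonconvex}
Theorem~\ref{thm:main} remains true when ``convex'' is replaced by ``connected''.
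\end{theorem}

\subsection{Earlier work}
The proof in~\cite{vLZ} builds an invariant distance on $\Omega$ and rescales by homotheties at an extreme point to show that $\Aut(\Omega)$ is not discrete. It then identifies this group, using work of Farb and Weinberger, results of Vey and Benoist on divisible cones, cohomological dimension, and the classification of simple Lie groups. We keep the idea of rescaling from~\cite{vLZ}, but we rescale at a generic boundary point and we never study the structure of $\Aut(\Omega)$.

Zimmer~\cite{Z2018} proved that the automorphism group of a bounded domain in a flag manifold acts properly, and that cocompactness forces a dual form of convexity. Chalumeau and Galiay~\cite{CG2024} proved Theorem~\ref{thm:nonconvex} for $p=q=2$, under a hypothesis weaker than cocompactness, as part of a rigidity theorem for Einstein universes. Galiay~\cite{G2024} treated Shilov boundaries of tube type. In~\cite[Section 1.3]{G2026} the rigidity of bounded divisible domains in general real Grassmannians is listed as open.

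Recognizing a domain by rescaling at a point of non-degenerate curvature is a classical method. In projective geometry it goes back to Benz\'ecri~\cite{B1960}. Together with Alexandrov's theorem it shows that a divisible convex set other than an ellipsoid has degenerate curvature almost everywhere (see~\cite{B2008}). The complex analogue is the Wong--Rosay theorem~\cite{W1977,R1979}; see also~\cite{F1989}. The new observation here is that for $p,q>1$ the required non-degeneracy is \emph{automatic} (Proposition~\ref{prop:rescaling}).

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
There are three steps.

\medskip
\noindent\textbf{Step 1: Measuring rank one directions.} Let $F(Y;X)$ be the Hilbert norm at $Y\in\Omega$ of a rank one matrix $X$. The derivative of a projective transformation has the form $X\mapsto AXB$. So by cocompactness $F(Y;\alpha\beta^\top)$ is uniformly comparable to a norm of $\alpha$ times a norm of $\beta$.

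\medskip
\noindent\textbf{Step 2: Rescaling.} At a twice differentiable boundary point the normal has rank one, and we may take it to be $e_1e_1^\top$. Move a distance $\epsilon^2$ along the normal and let $F_{ij}$ be the norm of $e_ie_j^\top$ there. Step 1 gives
\begin{align*}
F_{11}F_{22}\asymp F_{12}F_{21}.
\end{align*}
Now $F_{11}\asymp\epsilon^{-2}$, while $F_{22}\gtrsim1$ because $\Omega$ is bounded, and $F_{12},F_{21}\lesssim\epsilon^{-1}$ because the curvature is finite. Hence all of these bounds are sharp. It follows that the parabolic rescalings of $\Omega$ accumulate on a projective copy $\Omega_\infty$ of $\Omega$.

\medskip
\noindent\textbf{Step 3: Finding the quadratic form.} One linear slice of $\Omega_\infty$ is bounded by the graph of a quadratic form. The $p$-planes in this slice already sweep out a dense part of a quadric cone $\{Q\geq0\}\subset\Rb^{p+q}$. We deduce that $\Omega_\infty$ is the set of planes on which $Q$ is positive definite.

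\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
A \emph{domain} is a non-empty connected open set. We write vectors of $\Rb^{p+q}=\Rb^p\oplus\Rb^q$ as $(v,w)$. Let $\Mb$ be the space of real $q$-by-$p$ matrices, and identify $X\in\Mb$ with the plane $\{(v,Xv):v\in\Rb^p\}$. Every affine chart is a translate of $\Mb$ under $\PGL_{p+q}(\Rb)$, so we may always work in this chart. Closures and boundaries of sets of planes are taken in the Grassmannian.

We give $\Mb$ the inner product $\ip{X,Y}=\tr(X^\top Y)$ and its norm $\abs{X}$, so that $|\alpha\beta^\top|=\abs{\alpha}\abs{\beta}$. The notation $a\lesssim b$ means $a\leq cb$, where $c>0$ is independent of the vectors and of the parameters $n,\epsilon$ involved. We write $a\asymp b$ when $a\lesssim b\lesssim a$.

For a quadratic form $Q$ on $\Rb^{p+q}$ of signature $(p,q)$, let $\Bc_Q$ be the set of $p$-planes on which $Q$ is positive definite. If $Q=\abs{v}^2-\abs{w}^2$ then $\Bc_Q=\Bc_{q,p}$. By Sylvester's law of inertia every $\Bc_Q$ is therefore projectively isomorphic to $\Bc_{q,p}$, and in particular connected.

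\subsection{Projective maps in the chart}\label{subsec:coords}
Suppose $g\in\PGL_{p+q}(\Rb)$ maps $Z\in\Mb$ to $Y\in\Mb$. The stabilizer of the plane $0\in\Mb$ is block upper triangular, so $g$ is represented by a matrix
\begin{align}\label{eq:matrix}
\begin{pmatrix}\Id_p&0\\Y&\Id_q\end{pmatrix}
\begin{pmatrix}B^{-1}&B^{-1}C\\0&A\end{pmatrix}
\begin{pmatrix}\Id_p&0\\-Z&\Id_q\end{pmatrix}
\end{align}
with $A\in\GL_q(\Rb)$, $B\in\GL_p(\Rb)$, and $C$ a $p$-by-$q$ matrix. We call $(Z,Y,A,B,C)$ \emph{coordinates} for $g$. The pair $(A,B)$ may be replaced by $(\mu A,\mu^{-1}B)$ for any $\mu\neq0$. If $g_n$ is a sequence for which $Z_n,Y_n,A_n^{\pm1},B_n^{\pm1},C_n$ are bounded, then \eqref{eq:matrix} shows that a subsequence converges in $\PGL_{p+q}(\Rb)$.

The plane $g(Z+X)$ lies in $\Mb$ exactly when $\Id_p+CX$ is invertible, and then
\begin{align*}
g(Z+X)=Y+AX(\Id_p+CX)^{-1}B.
\end{align*}
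If $X$ has rank one and $\tau=\tr(CX)$, then $XCX=\tau X$ and $\det(\Id_p+tCX)=1+t\tau$. Hence
\begin{align}\label{eq:line}
g(Z+tX)=Y+\frac{t}{1+t\tau}AXB\qquad\text{whenever }1+t\tau\neq0.
\end{align}

\subsection{Alexandrov's theorem}
This is the one non-elementary result that we use.

\begin{theorem}[{\cite{A1939}, see \cite[Section 6.4]{EG1992}}]\label{thm:alexandrov}
Let $\varphi$ be a convex function on an open convex subset of $\Rb^d$. For almost every $T_0$ there are a linear form $\ell$ and a quadratic form $\kappa$ such that
\begin{align*}
\varphi(T_0+T)=\varphi(T_0)+\ell(T)+\kappa(T)+o(\abs{T}^2)\qquad\text{as }T\to0.
\end{align*}
\end{theorem}

\begin{definition}\label{defn:regular}
Let $\Omega\subset\Mb$ be open. A point $X_0\in\Mb\cap\partial\Omega$ is \emph{regular} if there are a non-zero $N\in\Mb$ and a quadratic form $\kappa$ on $\Mb$ with the following property. For each $\eta>0$, all sufficiently small $X$ satisfy
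\begin{align*}
\ip{N,X}>\kappa(X)+\eta\abs{X}^2&\ \Longrightarrow\ X_0+X\in\Omega,\\
\ip{N,X}<\kappa(X)-\eta\abs{X}^2&\ \Longrightarrow\ X_0+X\notin\Omega.
\end{align*}
\end{definition}

If $\Omega$ is locally the strict epigraph of a function, then any second order expansion of that function gives a regular point. So by Theorem~\ref{thm:alexandrov}, \emph{every bounded convex domain in $\Mb$ has a regular boundary point}.

\section{An invariant norm}\label{sec:norm}

Let $\Omega\subset\Mb$ be bounded and open. Given $Z\in\Omega$ and $X\in\Mb$ of rank one, let $(-t_-,t_+)$ be the component of $0$ in $\{t\in\Rb:Z+tX\in\Omega\}$, and set
\begin{align*}
F_\Omega(Z;X)=\frac1{t_-}+\frac1{t_+}.
\end{align*}
This is the infinitesimal form of the Kobayashi type construction in~\cite{vLZ}, which is modeled on~\cite{K1977}. Clearly
\begin{align}\label{eq:trivial}
\frac{2\abs{X}}{\diam\Omega}\leq F_\Omega(Z;X)\leq\frac{2\abs{X}}{\dist(Z,\partial\Omega)}.
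\end{align}

\begin{lemma}\label{lem:product}
Suppose $\Omega\subset\Mb$ is bounded and open and $K\subset\Omega$ is compact. If $g\in\Aut(\Omega)$ has coordinates $(Z,Y,A,B,C)$ with $Z\in K$, then $\abs{C}\lesssim1$ and
\begin{align*}
F_\Omega(Y;\alpha\beta^\top)\asymp|A^{-1}\alpha|\,|(B^\top)^{-1}\beta|
\end{align*}
for all non-zero $\alpha\in\Rb^q$ and $\beta\in\Rb^p$. The constants depend only on $\Omega$ and $K$.
\end{lemma}

\begin{proof}
Let $X$ have rank one, let $t_\pm$ be as above, and put $\tau=\tr(CX)$. Since $g\overline\Omega=\overline\Omega\subset\Mb$, the function $1+t\tau$ is positive on $[-t_-,t_+]$. Thus $\abs{\tau}\leq F_\Omega(Z;X)\lesssim\abs{X}$. Taking $X=e_ie_j^\top$ bounds the entries of $C$.

The map $g$ preserves $\Omega$ and $\partial\Omega$. So by \eqref{eq:line}, the numbers $t'_\pm$ attached to $(Y;AXB)$ satisfy $1/t'_\pm=1/t_\pm\pm\tau$. Adding these and using \eqref{eq:trivial},
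\begin{align*}
F_\Omega(Y;AXB)=F_\Omega(Z;X)\asymp\abs{X}.
\end{align*}
Now take $X=A^{-1}\alpha\beta^\top B^{-1}$.
\end{proof}

The next lemma combines Zimmer's properness theorem~\cite{Z2018} with an enlargement argument from~\cite[Section 3.2]{CG2024}. In our coordinates it has a direct proof.

\begin{lemma}\label{lem:closed}
Suppose $\Omega\subset\Omega'$ are bounded open subsets of $\Mb$. If $\Aut(\Omega)$ acts cocompactly on $\Omega$ and preserves $\Omega'$, then $\Omega'\cap\partial\Omega=\emptyset$.
\end{lemma}

\begin{proof}
Let $Y\in\Omega'\cap\overline\Omega$. By cocompactness there are $g_n\in\Aut(\Omega)$ and $Z_n\to Z\in\Omega$ with $Y_n:=g_nZ_n\to Y$. Choose coordinates $(Z_n,Y_n,A_n,B_n,C_n)$ with $|A_n^{-1}e_1|=1$. Apply Lemma~\ref{lem:product} and \eqref{eq:trivial} to $\Omega'$. We find that $C_n$ is bounded and
\begin{align*}
|A_n^{-1}\alpha|\,|(B_n^\top)^{-1}\beta|\asymp\abs{\alpha}\abs{\beta}.
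\end{align*}
Setting $\alpha=e_1$ shows that $B_n^{\pm1}$ is bounded, and then so is $A_n^{\pm1}$. Along a subsequence $g_n\to g$ with $gZ=Y$. Then $g_n^{-1}Y\to Z\in\Omega$, so $Y\in g_n\Omega=\Omega$ for large $n$.
\end{proof}

\section{The geometry near the boundary}\label{sec:boundary}

For an open set $\Omega\subset\Gr_p(\Rb^{p+q})$, let $\Cc(\Omega)\subset\Rb^{p+q}$ be the closure of the union of the planes in $\Omega$, and let $\Cc^\circ(\Omega)$ be its interior. Every plane in $\overline\Omega$ is contained in $\Cc(\Omega)$. Define
\begin{align*}
\wh\Omega=\{x\in\Gr_p(\Rb^{p+q}):x\setminus\{0\}\subset\Cc^\circ(\Omega)\}.
\end{align*}
These constructions commute with projective transformations.

\begin{proposition}\label{prop:cone}
Suppose $\Omega$ is open and bounded in some affine chart, and $\Aut(\Omega)$ acts cocompactly on $\Omega$. Then $\Omega\subset\wh\Omega$ and $\wh\Omega\cap\partial\Omega=\emptyset$.
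\end{proposition}

\begin{proof}
We may assume $\Omega\subset\{X\in\Mb:\abs{X}\leq R\}$. The map $(v,X)\mapsto(v,Xv)$ is open where $v\neq0$. So the non-zero vectors lying in planes of $\Omega$ form an open set, and $\Omega\subset\wh\Omega$. The set $\wh\Omega$ is open and $\Aut(\Omega)$-invariant. It is a bounded subset of $\Mb$ because $\Cc(\Omega)\subset\{\abs{w}\leq R\abs{v}\}$. Now apply Lemma~\ref{lem:closed}.
\end{proof}

Say that a non-zero $N\in\Mb$ is an \emph{inner normal} at $X_0\in\partial\Omega$ if, for some $\lambda>0$, the Euclidean ball
\begin{align*}
\{X_0+X:\ip{N,X}>\lambda\abs{X}^2\}
\end{align*}
is contained in $\Omega$. At a regular point, the matrix $N$ of Definition~\ref{defn:regular} is an inner normal, as one sees by taking $\lambda$ large.

\begin{lemma}\label{lem:normal}
Suppose $\Omega\subset\Mb$ is bounded and open, and $N$ is an inner normal at $X_0\in\partial\Omega$.
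\begin{enumerate}
\item If $v\neq0$ and no plane of $\Omega$ contains $(v,X_0v)$, then $N=uv^\top$ for some $u\in\Rb^q$.
\item If $\Aut(\Omega)$ acts cocompactly on $\Omega$, then $N$ has rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the affine subspace $X_0+\{X:Xv=0\}$ misses $\Omega$. It therefore misses the ball, so it is orthogonal to $N$. This says that each row of $N$ is a multiple of $v^\top$. In (2), Proposition~\ref{prop:cone} provides a non-zero vector $(v,X_0v)\notin\Cc^\circ(\Omega)$, and (1) applies to it.
\end{proof}

\section{Rescaling}\label{sec:rescaling}

Let $E=e_1e_1^\top\in\Mb$. Write $D_\epsilon$ for the diagonal matrix $\diag(\epsilon,1,\dots,1)$, of size $p$ or $q$ as the context requires. The map
\begin{align*}
\Lambda_\epsilon(X)=D_\epsilon^{-1}XD_\epsilon^{-1}
\end{align*}
is induced by $(v,w)\mapsto(D_\epsilon v,D_\epsilon^{-1}w)$, so it is an element of $\PGL_{p+q}(\Rb)$ preserving $\Mb$. The following proposition is the heart of the proof.

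\begin{proposition}\label{prop:rescaling}
Suppose $p,q>1$, the set $\Omega\subset\Mb$ is bounded and open, and $\Aut(\Omega)$ acts cocompactly on $\Omega$. If $E$ is an inner normal at $0\in\partial\Omega$, then there are $\epsilon_n\to0$ and $g_n\in\Aut(\Omega)$ such that $\Lambda_{\epsilon_n}g_n$ converges to some $\phi\in\PGL_{p+q}(\Rb)$. Moreover $E\in\phi\Omega\subset\Mb$.
\end{proposition}

\begin{proof}
Fix $\lambda$ with $\{X:\ip{E,X}>\lambda\abs{X}^2\}\subset\Omega$, and fix a compact $K\subset\Omega$ whose translates cover $\Omega$. Let $\epsilon>0$ satisfy $\epsilon^2\leq1/(2\lambda)$, and put $Y=\epsilon^2E\in\Omega$.

Since $0\notin\Omega$ and $tE\in\Omega$ for $0<t<1/\lambda$, we have $F_\Omega(Y;E)\asymp\epsilon^{-2}$. If $X\perp E$ and $\abs{X}<\epsilon/\sqrt{2\lambda}$, then $Y+X$ lies in the ball. So $F_\Omega(Y;X)\lesssim\abs{X}/\epsilon$ for every $X\perp E$ of rank one.

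Choose $g_\epsilon\in\Aut(\Omega)$ with coordinates $(Z,Y,A,B,C)$, where $Z\in K$. Put $G=A^{-1}$ and $H=(B^\top)^{-1}$. By Lemma~\ref{lem:product}, the two estimates above and the lower bound in \eqref{eq:trivial} become
\begin{align}
\abs{Ge_1}\abs{He_1}&\asymp\epsilon^{-2},\label{eq:normal}\\
\abs{G\alpha}\abs{H\beta}&\lesssim\epsilon^{-1}\abs{\alpha}\abs{\beta}&&\text{if $\alpha\perp e_1$ or $\beta\perp e_1$,}\label{eq:tangent}\\
\abs{G\alpha}\abs{H\beta}&\gtrsim\abs{\alpha}\abs{\beta}&&\text{for all $\alpha,\beta$.}\label{eq:bounded}
\end{align}

Normalize $(A,B)$ so that $\abs{Ge_1}=\abs{He_1}$. By \eqref{eq:normal}, both are comparable to $\epsilon^{-1}$. Taking one of the two vectors in \eqref{eq:tangent} to be $e_1$ gives
\begin{align*}
\abs{G\alpha'}\lesssim\abs{\alpha'}\quad\text{and}\quad\abs{H\beta'}\lesssim\abs{\beta'}\qquad\text{for }\alpha'\perp e_1,\ \beta'\perp e_1.
\end{align*}
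Since $p>1$ we may take $\beta=e_2$ in \eqref{eq:bounded}, and we get $\abs{G\alpha}\gtrsim\abs{\alpha}$ for all $\alpha$.

Now write $\alpha=\alpha_1e_1+\alpha'$ with $\alpha'\perp e_1$. Then $\abs{G\alpha}\lesssim\epsilon^{-1}\abs{\alpha_1}+\abs{\alpha'}$. Conversely $\abs{\alpha'}\leq\abs{\alpha}\lesssim\abs{G\alpha}$, and so
\begin{align*}
\epsilon^{-1}\abs{\alpha_1}\lesssim\abs{G(\alpha_1e_1)}\leq\abs{G\alpha}+\abs{G\alpha'}\lesssim\abs{G\alpha}.
\end{align*}
Thus $\abs{G\alpha}\asymp|D_\epsilon^{-1}\alpha|$. Since $q>1$, the same argument gives $\abs{H\beta}\asymp|D_\epsilon^{-1}\beta|$. In other words, the matrices $D_\epsilon^{-1}A$ and $BD_\epsilon^{-1}$ and their inverses are bounded independently of $\epsilon$.

The map $\Lambda_\epsilon g_\epsilon$ has coordinates $(Z,E,D_\epsilon^{-1}A,BD_\epsilon^{-1},C)$, and $C$ is bounded by Lemma~\ref{lem:product}. So along some sequence $\epsilon_n\to0$ the maps $\phi_n=\Lambda_{\epsilon_n}g_{\epsilon_n}$ converge to some $\phi\in\PGL_{p+q}(\Rb)$, and $\phi^{-1}E=\lim\phi_n^{-1}E\in K$. Finally, if $x\in\phi\Omega$ then $\phi_n^{-1}x\in\Omega$ for large $n$, and so $x\in\Lambda_{\epsilon_n}\Omega\subset\Mb$.
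\end{proof}

\begin{remark}
The vectors $e_2\in\Rb^p$ and $e_2\in\Rb^q$ were essential. In projective space the proposition fails already for a triangle at an interior point of an edge: there the rescaled domains converge to a half-plane.
\end{remark}

\section{Finishing the proof of Theorem~\ref{thm:main}}\label{sec:final}

Bounded convex domains have regular points, so it is enough to prove the following.

\begin{theorem}\label{thm:final}
Suppose $p,q>1$ and $\Omega\subset\Mb$ is a bounded domain on which $\Aut(\Omega)$ acts cocompactly. If $\partial\Omega$ has a regular point, then $\Omega$ is projectively isomorphic to $\Bc_{q,p}$.
\end{theorem}

Fix such an $\Omega$ for the remainder of the section, and let $X_0,N,\kappa$ be as in Definition~\ref{defn:regular}. By Lemma~\ref{lem:normal}, $N$ has rank one. Translations and maps $X\mapsto O_1XO_2$ with $O_1,O_2$ orthogonal are both projective and isometric. After applying them and dividing $(N,\kappa)$ by $\abs{N}$, we may assume that $X_0=0$ and $N=E$.

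Let $\phi=\lim\Lambda_{\epsilon_n}g_n$ be given by Proposition~\ref{prop:rescaling}, and set $\Omega_\infty=\phi\Omega$. Then $E\in\Omega_\infty\subset\Mb$. Proposition~\ref{prop:cone} applies to $\Omega_\infty$, since this domain is bounded in the chart $\phi\Mb$.

\subsection{A slice of the limit}
For $a\in\Rb$, $b\in\Rb^{p-1}$ and $c\in\Rb^{q-1}$, put
\begin{align*}
X(a,b,c)=\begin{pmatrix}a&b^\top\\c&0\end{pmatrix}\in\Mb
\qquad\text{and}\qquad
k(b,c)=\kappa\big(X(0,b,c)\big).
\end{align*}

\begin{lemma}\label{lem:slice}\
\begin{enumerate}
\item If $a\geq k(b,c)$, then $X(a,b,c)\in\overline{\Omega_\infty}$.
\item If $a=k(b,c)$, then $X(a,b,c)\in\partial\Omega_\infty$.
\item If $b\neq0$, then $k(b,0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=X(a,b,c)$ and $X_\epsilon=\Lambda_\epsilon^{-1}X=X(\epsilon^2a,\epsilon b,\epsilon c)$. Then $\abs{X_\epsilon}=O(\epsilon)$ and
\begin{align*}
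\ip{E,X_\epsilon}-\kappa(X_\epsilon)=\epsilon^2\big(a-k(b,c)\big)+O(\epsilon^3).
\end{align*}
So for small $\epsilon$ we have $X_\epsilon\in\Omega$ if $a>k(b,c)$, and $X_\epsilon\notin\Omega$ if $a<k(b,c)$. Since $g_n^{-1}X_{\epsilon_n}\to\phi^{-1}X$, we get $X\in\overline{\Omega_\infty}$ in the first case and $X\notin\Omega_\infty$ in the second. Both conclusions are closed conditions on $X$, so both hold when $a=k(b,c)$. This proves (1) and (2).

Suppose $b\neq0$ and $k(b,0)\leq0$. By (1), $\phi^{-1}$ maps the whole line $\Rb\cdot X(0,b,0)$ into the bounded set $\overline\Omega\subset\Mb$. The line has a rank one direction, so this contradicts \eqref{eq:line}: the function $t/(1+t\tau)$ is unbounded for every $\tau$.
\end{proof}

\subsection{The quadratic form}
Write $v=(s,y)\in\Rb\oplus\Rb^{p-1}$ and $w=(t,z)\in\Rb\oplus\Rb^{q-1}$. Define
\begin{align*}
f(y,z)=\min_{b\in\Rb^{p-1}}\big(k(b,z)+b\cdot y\big)
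\qquad\text{and}\qquad
Q(v,w)=st-f(y,z).
\end{align*}
By Lemma~\ref{lem:slice}(3) the minimum is attained exactly at the unique solution $b$ of $y=-\nabla_bk(b,z)$. This solution is linear in $(y,z)$, so $f$ and $Q$ are quadratic forms.

\begin{lemma}\label{lem:form}\
\begin{enumerate}
\item If $a>k(b,c)$, then $Q$ is positive definite on the plane $X(a,b,c)$. If $a=k(b,c)$, then $Q$ is positive on this plane outside a single line.
\item Every vector $(v,w)$ with $s=1$ lies in a plane $X(a,b,c)$ for which $a-k(b,c)=Q(v,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X=X(a,b,c)$ we have $Xv=(as+b\cdot y,\,sc)$, and hence
\begin{align*}
Q(v,Xv)=\big(a-k(b,c)\big)s^2+\big[k(sb,sc)+sb\cdot y-f(y,sc)\big].
\end{align*}
The bracket is non-negative, and it vanishes exactly when $y=-s\nabla_bk(b,c)$. This gives (1). For (2), take $c=z$, let $b$ attain the minimum defining $f(y,z)$, and put $a=t-b\cdot y$.
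\end{proof}

In particular $Q$ is positive definite on the plane $E=X(1,0,0)$.

\begin{lemma}\label{lem:quadric}
$\Cc(\Omega_\infty)=\{Q\geq0\}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:form}(2) and~\ref{lem:slice}(1), the closed cone $\Cc(\Omega_\infty)$ contains $\{Q>0,\ s\neq0\}$. So it contains the open set $\{Q>0\}$, and
\begin{align}\label{eq:positive}
\{Q>0\}\subset\Cc^\circ(\Omega_\infty).
\end{align}
If $Q(n)=0$ and $Q(m)>0$, then $Q(n+\theta m)>0$ for all $\theta\neq0$ of a suitable sign. Hence $\{Q\geq0\}$ is the closure of $\{Q>0\}$, and it too lies in $\Cc(\Omega_\infty)$.

For the other inclusion, fix $v$ with $s=1$. Suppose that $Q(v,Xv)=0$ for some $X\in\Omega_\infty$. By Lemmas~\ref{lem:form}(2) and~\ref{lem:slice}(2), the vector $n=(v,Xv)$ also lies in a plane $X'=X(k(b,c),b,c)\in\partial\Omega_\infty$. The non-zero multiples of $n$ belong to $\Cc^\circ(\Omega_\infty)$ because $X\in\Omega_\infty$. All other non-zero vectors of $X'$ belong to $\Cc^\circ(\Omega_\infty)$ by Lemma~\ref{lem:form}(1) and \eqref{eq:positive}. So $X'\in\wh{\Omega_\infty}\cap\partial\Omega_\infty$, contrary to Proposition~\ref{prop:cone}.

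Thus $X\mapsto Q(v,Xv)$ has no zero on the connected set $\Omega_\infty\subset\Mb$. It is positive at $E$, hence on all of $\Omega_\infty$. By homogeneity and continuity in $v$, we conclude that $Q\geq0$ on every plane of $\Omega_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}]
Since $\Omega$ is bounded in $\Mb$, the cone $\Cc(\Omega)$ meets $\{0\}\oplus\Rb^q$ only at the origin. By Lemma~\ref{lem:quadric}, $Q$ is therefore negative definite on the $q$-plane $\phi(\{0\}\oplus\Rb^q)$. It is positive definite on the $p$-plane $E$, so it has signature $(p,q)$. Consequently $\Cc^\circ(\Omega_\infty)=\{Q>0\}$ and $\wh{\Omega_\infty}=\Bc_Q$. By Proposition~\ref{prop:cone}, $\Omega_\infty$ is open and closed in the connected set $\Bc_Q$. Hence $\phi\Omega=\Bc_Q$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}, and so of Theorem~\ref{thm:vlz}.

\appendix

\section{Proof of Theorem~\ref{thm:nonconvex}}\label{sec:nonconvex}

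In view of Theorem~\ref{thm:final}, we only have to prove the following.

\begin{proposition}\label{prop:regular}
Suppose $\Omega\subset\Mb$ is a bounded domain on which $\Aut(\Omega)$ acts cocompactly. Then $\partial\Omega$ has a regular point.
\end{proposition}

Fix such an $\Omega$. Let $\Omega^*$ be the set of $q$-planes which are transverse to every plane of $\Omega$. The first lemma is Zimmer's dual convexity theorem~\cite{Z2018}, proved here as in~\cite{CG2024}.

\begin{lemma}\label{lem:dual}
The set $\Omega^*$ is compact, and every plane in $\partial\Omega$ meets some $\xi\in\Omega^*$ non-trivially.
\end{lemma}

\begin{proof}
The non-zero vectors lying in planes of $\Omega$ form an open set, so $\Omega^*$ is closed. Therefore the set $\Omega'$ of $p$-planes transverse to every $\xi\in\Omega^*$ is open. It contains $\Omega$ and is $\Aut(\Omega)$-invariant.

Suppose $\abs{X}\leq R$ on $\Omega$. A vector $(v,w)$ with $\abs{w}>R\abs{v}$ lies in the $q$-plane
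\begin{align*}
\big\{\big(\abs{w}^{-2}(w\cdot w')\,v,\ w'\big):w'\in\Rb^q\big\}.
\end{align*}
All non-zero vectors of this plane satisfy the same strict inequality, so it belongs to $\Omega^*$. Hence every plane of $\Omega'$ lies in $\{\abs{w}\leq R\abs{v}\}$, and $\Omega'$ is a bounded subset of $\Mb$. Now apply Lemma~\ref{lem:closed}.
\end{proof}

Each $\xi\in\Omega^*$ is the kernel of a $p$-by-$(p+q)$ matrix $(L_1\ L_2)$ with orthonormal rows. The polynomial
\begin{align*}
P(X)=\det(L_1+L_2X)
\end{align*}
vanishes exactly when $X\cap\xi\neq\{0\}$. As $\Omega$ is connected, after changing the sign of a row we have $P>0$ on $\Omega$. Let $\Pc$ be the set of all polynomials obtained in this way which are positive on $\Omega$. By Lemma~\ref{lem:dual}, $\Pc$ is compact and each point of $\partial\Omega$ is a zero of some $P\in\Pc$.

A point of $\partial\Omega$ nearest to a given point of $\Omega$ has a unit inner normal $N$. Translate so that this boundary point is $0$.

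\begin{lemma}\label{lem:gradient}
If $P\in\Pc$ and $P(0)=0$, then $dP_0(N)>0$.
\end{lemma}

\begin{proof}
If $v\neq0$ and $L_1v=0$, then $(v,0)\in\xi$, so no plane of $\Omega$ contains $(v,0)$. By Lemma~\ref{lem:normal}(1), $N=uv^\top$ for some $u$. Hence $\ker L_1$ is a line, and the adjugate of $L_1$ is $v\ell^\top$ with $\ell\neq0$ and $\ell^\top L_1=0$. The rows of $(L_1\ L_2)$ are independent, so $\ell^\top L_2\neq0$. Therefore $dP_0(X)=\ell^\top L_2Xv$ is not identically zero. Since $P>0$ on a ball with inner normal $N$ at $0$, the gradient of $P$ at $0$ is a positive multiple of $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Write $X=T+sN$ with $T\perp N$. By Lemma~\ref{lem:gradient} and the compactness of $\Pc$, there are $c,h>0$ with the following property: every $P\in\Pc$ having a zero in the box $\{\abs{T}\leq h,\ \abs{s}\leq h\}$ satisfies $\partial_sP\geq c$ on the whole box. The derivatives of order at most two of the members of $\Pc$ are uniformly bounded on this box.

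For $0<\delta<h$, let $\Pc_\delta$ consist of those $P\in\Pc$ with a zero of norm at most $\delta$. Fix $\delta$ so small that $\abs{P(T)}<ch$ whenever $P\in\Pc_\delta$ and $\abs{T}<\delta$. For such $P$ and $T$, the increasing function $s\mapsto P(T+sN)$ has exactly one zero $\varphi_P(T)$ in $(-h,h)$. By implicit differentiation, the second derivatives of $\varphi_P$ are bounded uniformly in $P$. So if
\begin{align*}
\varphi=\sup_{P\in\Pc_\delta}\varphi_P,
\end{align*}
then $\varphi(T)+\mu\abs{T}^2$ is convex on $\{\abs{T}<\delta\}$ for some $\mu$. In particular $\varphi$ is continuous. Also $\varphi(0)=0$, because $P(0)\geq0$ for all $P\in\Pc$, with equality for some $P$.

Choose $0<r\leq\delta/2$ such that $\abs{\varphi(T)}<\delta/2$ for $\abs{T}<r$, and let $W=\{\abs{T}<r,\ \abs{s}<\delta/2\}$. We claim that
\begin{align*}
\Omega\cap W=\{s>\varphi(T)\}\cap W.
\end{align*}
At a point of $W$ with $s<\varphi(T)$ some $P\in\Pc$ is negative, so the point is not in $\Omega$. As $\Omega$ is open, this proves that the left side is contained in the right side. Each point of $\partial\Omega\cap W$ is a zero of some $P\in\Pc_\delta$, so it satisfies $s\leq\varphi(T)$. Thus the right side misses $\partial\Omega$. It is connected, and it contains the points $sN\in\Omega$ for small $s>0$. The claim follows.

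By Theorem~\ref{thm:alexandrov} applied to $\varphi(T)+\mu\abs{T}^2$, the function $\varphi$ has a second order expansion at some $T_0$ with $\abs{T_0}<r$. Then $T_0+\varphi(T_0)N$ is a regular point of $\partial\Omega$.
\end{proof}

\end{document}
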